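\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[textwidth=16cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\title{Singular points of energy-minimizing dielectric drops\\ via a high-contrast limit of the min--max problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\DIV}{\mathrm{div}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
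\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}

\begin{document}

\maketitle
\begin{abstract}
We consider a drop of dielectric liquid in a uniform electric field of strength $E$. Its shape and the electrostatic potential solve a min--max problem for the difference of surface and field energy. Experiments and formal asymptotics have long indicated that such a drop develops singular tips when the permittivity ratio $\kappa$ and the field are large. We prove this for global energy minimizers in $\R^3$, without any symmetry assumption. If $\kappa$ is large and $E\ge C\kappa^{-5/12}$, then every minimizer has at least two boundary points at which there is no tangent plane and the field grows, in the mean, like $r^{-1/2}$. For $E\le c\kappa^{-5/12}$, minimizers are close to a ball in measure. The proof passes to the limit $\kappa\to\infty$ along min--max pairs by means of two one-sided inequalities, one for the shape and one for the potential.
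\end{abstract}

\tableofcontents

\section{Introduction}

The formation of sharp tips on liquid interfaces in electric and magnetic fields is a classical subject of continuum physics, see e.g.\ \cite{BS,Taylor}. Taylor \cite{Taylor} observed that a field growing like $r^{-1/2}$ can balance the surface tension of a conducting cone. For two dielectric liquids, Li, Halsey and Lobkovsky \cite{LHL} and Ramos and Castellanos \cite{RC} found infinite circular cones of this kind when the permittivity ratio $\kappa$ exceeds approximately $17.6$. These explicit solutions do not decide whether a \emph{finite} drop has singular points. For finite drops there are computations \cite{Sherwood} and the formal slender-body theory of Stone, Lister and Brenner \cite{SLB}. The latter predicts pointed ends above a field strength of order $\kappa^{-5/12}$, up to logarithmic factors.

In this paper, we settle the question for drops of least energy and large $\kappa$. The drop $\Omega\subset\R^3$ has unit volume, and the potential $u=Ex_1+\varphi$ solves
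\[
\DIV\big((1+(\kappa-1)\one_\Omega)\nabla u\big)=0\quad\text{in }\R^3.
\]
The pair $(\Omega,\varphi)$ is determined by the problem
\begin{equation}\label{eq:minmax}
\min_{|A|=1}\ \max_{\psi}\ \big\{P(A)-\calE(A,\psi)\big\},
\end{equation}
where $P$ is the perimeter and $\calE$ the electrostatic energy, see \eqref{eq:energy}. The same problem describes a linearly magnetizable ferrofluid drop.

The mathematical literature on such free interfaces is mainly concerned with partial regularity. For the joint minimization of perimeter and Dirichlet energy, we refer to Ambrosio and Buttazzo \cite{AB}, Lin \cite{Lin}, De Philippis and Figalli \cite{DF}, and Fusco and Julin \cite{FJ}, who also discuss Taylor cones. Closest to our setting are the works of Arroyo-Rabasa \cite{AR} on min--max problems from optimal design and of De Philippis, Hirsch and Vescovo \cite{DHV} on charged droplets. All these results leave room for a small singular set. To our knowledge, no minimizer of such a problem in three dimensions has been shown to have a singular point. For a body with \emph{prescribed} uniform polarization, the energy scaling and the macroscopic shape were studied in \cite{KN,KS}.

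The main difficulty is that \eqref{eq:minmax} is not convex in the shape, and we have no symmetry of minimizers at our disposal. Buryachenko, Glitzky, Liero and Zwicknagl \cite{BGLZ}, building on Attouch and Wets \cite{AW}, derive an electro-elastic plate model from a functional of the same form. They follow the optimal pairs themselves, obtain compactness from the Poisson equation, and identify the limit by two separate one-sided inequalities, one for each variable. We also use one inequality for each variable, in the limit $\kappa\to\infty$, after zooming in on a point where the potential is extremal on the drop. The inequality for the shape shows that the part of the drop with nearly extremal potential becomes perimeter minimizing, and hence flat. The inequality for the potential carries this information to the next larger scale. Starting from a regular point, one would reach the scale at which the pressure acts, where a flat interface is impossible.

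For this argument, the field outside the drop has to be negligible. Here thin structures enter. Evaluating the electrostatic energy on a tree of wires of thickness $\kappa^{-1/2}$, we show that a minimizer cannot sustain a field of mean size much larger than $\kappa^{-1/4}r^{-1/2}$ at a small scale $r$. The tree is the dyadic construction known from branched transport \cite{Xia}.

Our main result is Theorem~\ref{thm:main}, which can be summarized as follows. Let $\kappa$ be large. If $E\ge C_*\kappa^{-5/12}$, then the points of a minimizing drop at which the potential is largest or smallest are singular. If $E\le c_*\kappa^{-5/12}$, then the drop is close to a ball in measure. Thus the transition takes place at the field strength predicted in \cite{SLB}, with no logarithmic correction. The singularities have the scaling of a Taylor cone, but we do not claim that they are circular cones.

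Outline of the paper: Section~\ref{sec:model} introduces the model. Section~\ref{sec:prelim} contains the existence of minimizers and the a priori bounds. In Section~\ref{sec:main}, we prove an abstract convergence result and deduce the main theorem. Section~\ref{sec:concl} lists what remains open. The appendix contains the quoted results and two constructions.

\section{Setup for the dielectric drop model}\label{sec:model}

\subsection{Notation}
\begin{itemize}
\item We write $x=(x_1,x')\in\R\times\R^2$. The open ball of radius $r$ about $x$ is $B_r(x)$, and we omit the center when it is fixed. Moreover, $Q_r:=(-r/2,r/2)^3$.
\item $\calY$ is the class of subsets of $\R^3$ with finite volume $|A|$ and finite perimeter $P(A)$. The perimeter in a Borel set $U$ is $P(A;U)$. Each set is identified with its set of points of density one.
\item $\calV:=\{\psi\in L^6(\R^3):\nabla\psi\in L^2(\R^3,\R^3)\}$.
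\item $v^\pm:=\max\{\pm v,0\}$, and $\fint$ denotes an average.
\item $c,C>0$ are universal constants that may change from line to line. Any dependence is indicated by a subscript, as in $C_\kappa$ or $C_R$.
\end{itemize}

\subsection{Energy functional and non-dimensionalization}

Let a drop with volume $V$, surface tension $\gamma$ and permittivity $\eps_{\rm in}$ be surrounded by a medium of permittivity $\eps_{\rm out}<\eps_{\rm in}$. Let $E_\infty$ be the strength of the applied field. We measure lengths in units of $V^{1/3}$ and energies in units of $\gamma V^{2/3}$, and we set
\[
\kappa:=\frac{\eps_{\rm in}}{\eps_{\rm out}},\qquad \chi:=\kappa-1,\qquad E^2:=\frac{\eps_{\rm out}E_\infty^2V^{1/3}}{2\gamma},\qquad \sigma_A:=1+\chi\one_A .
\]
The free energy of $(A,\psi)\in\calY\times\calV$ is
\begin{equation}\label{eq:energy}
\calF(A,\psi):=P(A)-\calE(A,\psi),\qquad
\calE(A,\psi):=\int_{\R^3}|\nabla\psi|^2\dd x+\chi\int_A|Ee_1+\nabla\psi|^2\dd x .
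\end{equation}
The functional $\calE(A,\cdot)$ has a unique minimizer $\varphi_A\in\calV$. The total potential $u_A:=Ex_1+\varphi_A$ satisfies $\DIV(\sigma_A\nabla u_A)=0$. Testing the Euler--Lagrange equation with $\varphi_A$ gives the usual expression for the polarization energy,
\begin{equation}\label{eq:W}
W(A):=\min_{\calV}\calE(A,\cdot)=\chi E\int_A\partial_1u_A\dd x,\qquad 0\le W(A)\le\chi E^2|A| .
\end{equation}
We put
\[
\calJ(A):=\max_{\calV}\calF(A,\cdot)=P(A)-W(A),\qquad m:=\inf\{\calJ(A):A\in\calY,\ |A|=1\}.
\]
A \emph{minimizing drop} is a set $\Omega\in\calY$ with $|\Omega|=1$ and $\calJ(\Omega)=m$. Since $W(tA)=t^3W(A)$, rescaling to unit volume yields
\begin{equation}\label{eq:scaling}
W(A)\le|A|^{1/3}P(A)-m|A|\qquad\text{for all }A\in\calY.
\end{equation}

\subsection{The local limit model}

At small scales the volume constraint disappears. The remaining problem is most easily written in terms of the electric displacement.

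\begin{definition}\label{def:local}
Let $\Omega_*\subset\R^3$ have locally finite perimeter, let $u_*\in H^1_\loc(\R^3)$, and let $D_*:=\sigma_{\Omega_*}\nabla u_*$ be divergence free. We call $(\Omega_*,u_*)$ an \emph{entire minimizer} if
\[
P(\Omega_*;B)+\int_B\frac{|D_*|^2}{\sigma_{\Omega_*}}\dd x\le P(A;B)+\int_B\frac{|D_*+Y|^2}{\sigma_A}\dd x
\]
for every ball $B$, every set $A$ with $A\triangle\Omega_*\Subset B$, and every divergence-free $Y\in L^2(\R^3,\R^3)$ with support in $B$.
\end{definition}

\begin{definition}\label{def:sing}
A point $x_0$ is a \emph{singular point} of a set $\Omega$ if there is no sequence $r_j\to0$ along which $(\Omega-x_0)/r_j$ converges in $L^1_\loc$ to $\emptyset$, to $\R^3$, or to a half-space.
\end{definition}

In particular, a singular point lies on the boundary but not on the reduced boundary, and $\Omega$ is not a $C^1$ domain near it.

\subsection{Assumptions}

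\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} We have $\kappa\ge2$ and $E>0$, and $\Omega$ is a minimizing drop.
\item\label{A2} We have $E\ge C_*\kappa^{-5/12}$, with the universal constant $C_*$ from Proposition~\ref{prop:critical}.
\end{enumerate}
Under \ref{A1}, we abbreviate
\[
\sigma:=\sigma_\Omega,\qquad u:=u_\Omega,\qquad D:=\sigma\nabla u,\qquad \lambda:=\tfrac13P(\Omega)-m .
\]
The number $\lambda$ acts as the Lagrange multiplier of the volume constraint.

\section{Preliminary results}\label{sec:prelim}

\subsection{Properties for fixed permittivity}

We first show that \ref{A1} is not void. The argument follows that of Frank and Lieb \cite{FL} for the liquid drop model.

\begin{lemma}\label{lem:exist}
For all $\kappa>1$ and $E>0$ there is a minimizing drop.
\end{lemma}

\begin{proof}
By \eqref{eq:W}, a minimizing sequence $(\Omega_k)$ has bounded perimeter. By Theorem~\ref{thm:tools}(a), we may assume that $\Omega_k\to\Omega$ in $L^1_\loc$ with $0<|\Omega|\le1$. Let $s_k\to\infty$ so slowly that $|(\Omega_k\triangle\Omega)\cap B_{2s_k}|\to0$. We choose $r_k\in(s_k,2s_k)$ such that the sets $A_k:=\Omega_k\cap B_{r_k}$ and $A_k':=\Omega_k\setminus B_{r_k}$ satisfy
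\[
P(A_k)+P(A_k')\le P(\Omega_k)+2/s_k .
\]
Then $A_k\to\Omega$ in $L^1$.

By Theorem~\ref{thm:tools}(b), the fields $\nabla\varphi_{A'_k}$ are bounded in $L^2\cap L^p$ for some $p>2$. They are harmonic in $B_{r_k}$, so they tend to zero locally uniformly. Hence
\[
\int_{\R^3}\nabla\varphi_\Omega\cdot\nabla\varphi_{A_k'}\dd x\to0,\qquad
\int_{A_k}|\nabla\varphi_{A_k'}|^2\dd x\to0,\qquad
\int_{A_k'}|\nabla\varphi_\Omega|^2\dd x\to0 .
\]
For the second limit we used H\"older's inequality on $A_k\setminus B_R$ with $R$ large. The test potential $\varphi_\Omega+\varphi_{A_k'}$ therefore gives $W(\Omega_k)\le W(\Omega)+W(A_k')+o(1)$. Applying \eqref{eq:scaling} to $A_k'$ and to $\Omega$, we find
\[
m\ge\calJ(\Omega)+\liminf_{k\to\infty}\calJ(A_k')\ge\calJ(\Omega)+m(1-|\Omega|)\ge m+(1-|\Omega|^{1/3})P(\Omega).
\]
Thus $|\Omega|=1$ and $\calJ(\Omega)=m$.
\end{proof}

All local uses of minimality go through the next lemma.

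\begin{lemma}[Comparison inequalities]\label{lem:comp}
We assume \ref{A1}. Let $A\in\calY$ be such that $A\triangle\Omega$ is bounded, and set
\[
\delta:=|A|-1,\qquad \Gamma(A):=(1+\delta/3)\big(P(A)-P(\Omega)\big)+\lambda\delta .
\]
Then, for every divergence-free $Y\in L^2(\R^3,\R^3)$ with compact support,
\begin{align}
\min_{w\in\calV}\int_{\R^3}\Big\{\sigma|\nabla w|^2+(\sigma_A-\sigma)|\nabla u+\nabla w|^2\Big\}\dd x&\le\Gamma(A),\label{eq:primal}\\
\int_{\R^3}\Big\{\frac{|D|^2}{\sigma}-\frac{|D+Y|^2}{\sigma_A}\Big\}\dd x&\le\Gamma(A),\label{eq:dual}\\
-\kappa^2\int_{\Omega\setminus A}|\nabla u|^2\dd x&\le\Gamma(A).\label{eq:remove}
\end{align}
If $\lambda\ge0$, then for every center and almost every $\rho>0$,
\begin{equation}\label{eq:per}
P(\Omega;B_\rho)\le\calH^2(\partial B_\rho\setminus\Omega)+\lambda|B_\rho\setminus\Omega| .
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq:scaling}, $(1+\delta)^{1/3}\le1+\delta/3$ and $W(\Omega)=P(\Omega)-m$, we get $W(A)-W(\Omega)\le\Gamma(A)$. Since $\calE(\Omega,\varphi_\Omega+w)=W(\Omega)+\int\sigma|\nabla w|^2\dd x$, the left-hand side of \eqref{eq:primal} equals $W(A)-W(\Omega)$.

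With $\xi:=\nabla u+\nabla w$, the integrand in \eqref{eq:primal} is $\sigma_A|\xi|^2-2D\cdot\xi+|D|^2/\sigma$. We subtract $2Y\cdot\xi$, whose integral vanishes, and minimize pointwise in $\xi$. This gives \eqref{eq:dual}. The choice $Y=0$ yields \eqref{eq:remove}, and \eqref{eq:per} follows from \eqref{eq:remove} with $A=\Omega\cup B_\rho$.
\end{proof}

\subsection{The critical field strength}

\begin{proposition}\label{prop:critical}
There are universal constants $0<c_*<C_*$ such that the following holds under \ref{A1}.
\begin{enumerate}[label=(\roman*)]
\item If $E\le c_*\kappa^{-5/12}$, then $|\Omega\triangle B|\le C\kappa^{-1/24}$ for some ball $B$ of unit volume.
\item If $E\ge C_*\kappa^{-5/12}$, then $P(\Omega)\ge c\kappa^{1/6}$ and
\begin{equation}\label{eq:lambda}
\lambda\ge-m\ge c\kappa E^2\ge2\kappa^{1/6}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
1. By \eqref{eq:W} and Lemma~\ref{lem:polar},
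\[
W(\Omega)\le CE^2\kappa^{1/3}\big(\kappa^{3/4}P(\Omega)^{3/2}\big)^{2/3}=CE^2\kappa^{5/6}P(\Omega).
\]
In case (i) with $c_*$ small, it follows that $P(\Omega)\le2m\le2P(B)$. Using Lemma~\ref{lem:polar} once more, we get
\[
P(\Omega)-P(B)\le W(\Omega)\le CE^2\kappa^{3/4}\le C\kappa^{-1/12}.
\]
Theorem~\ref{thm:tools}(d) now gives (i).

2. Let $N$ and $T$ be given by Lemma~\ref{lem:tree} with $a=\kappa^{-1/2}$. Since $\chi\ge\kappa/2$,
\[
E=\int_NT\cdot\nabla u_N\dd x-\int_{Q_1}\partial_1\varphi_N\dd x\le\big(\chi^{-1/2}\|T\|_{L^2}+1\big)W(N)^{1/2}\le CW(N)^{1/2}.
\]
Hence \eqref{eq:scaling} yields $cE^2\le C\kappa^{-5/6}-m|N|$. As $|N|\le C/\kappa$, we obtain \eqref{eq:lambda} for large $C_*$. Finally, $c\kappa E^2\le-m\le W(\Omega)\le CE^2\kappa^{3/4}P(\Omega)^{3/2}$ gives the bound on $P(\Omega)$.
\end{proof}

\subsection{Local bounds}

It is essential that the constants in the next two lemmas depend neither on $\kappa$ nor on $E$. The first proof uses a dichotomy of the kind familiar from Lipschitz estimates for free boundary problems, cf.\ \cite{DS}.

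\begin{lemma}\label{lem:morrey}
We assume \ref{A1} and \ref{A2}. For every ball $B_r$ with $r\le1$,
\begin{equation}\label{eq:morrey}
\int_{B_r}\sigma|\nabla u|^2\dd x\le C(1+\lambda r)r^2 .
\end{equation}
\end{lemma}

\begin{proof}
1. We fix the center and put $J:=D/\sqrt\kappa$, $J_r:=\fint_{B_r}J\dd x$, $\beta(r):=r^{-3}|B_r\setminus\Omega|$, $b(r):=(\lambda+1/r)^{1/2}$, and
\[
X(r)^2:=\frac1{r^3}\Big(\int_{B_r}|J-J_r|^2\dd x+\chi\int_{B_r\setminus\Omega}|J|^2\dd x\Big).
\]
Then
\begin{equation}\label{eq:X}
\int_{B_r}\sigma|\nabla u|^2\dd x=r^3X(r)^2+|B_r||J_r|^2,\qquad \beta(r)|J_r|^2\le2X(r)^2 .
\end{equation}
By \eqref{eq:W} and \eqref{eq:lambda}, we have $\int_{B_1}\sigma|\nabla u|^2\dd x\le2E^2|B_1|+2W(\Omega)\le C\lambda$. Thus $X(1)+|J_1|\le C_0b(1)$ with a universal $C_0$.

2. For $r\le1$, we choose $\rho\in(r/2,r)$ with $P(\Omega\cup B_\rho)-P(\Omega)\le2r^2\beta(r)$. Let $H$ be the orthogonal projection of $J$ onto the gradients in $L^2(B_\rho,\R^3)$. The field $H$ is harmonic, and $Y:=\sqrt\kappa\,\one_{B_\rho}(H-J)$ is divergence free in $\R^3$. Therefore \eqref{eq:dual} with $A=\Omega\cup B_\rho$ gives
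\[
\int_{B_\rho}|J-H|^2\dd x+\chi\int_{B_\rho\setminus\Omega}|J|^2\dd x\le Cr^3b(r)^2\beta(r).
\]
The interior estimates for $H$ imply $X(\theta r)\le C\theta X(r)+C\theta^{-3/2}b(r)\beta(r)^{1/2}$ for $\theta<1/4$. We fix a small universal $\theta$ and use \eqref{eq:X} to obtain
\begin{equation}\label{eq:Xdecay}
X(\theta r)\le\tfrac14X(r)+C_1b(r)\min\{1,X(r)/|J_r|\},
\end{equation}
where the minimum is read as $1$ if $J_r=0$.

3. Let $r_j:=\theta^j$. Since $b(r_j)$ increases with $j$, induction in \eqref{eq:Xdecay} gives $X(r_j)\le Cb(r_j)$. Given $j$, let $i\le j$ be the largest index with $|J_{r_i}|\le\max\{C_0,4C_1\}\,b(r_i)$. It exists by Step~1. For $i<l\le j$, \eqref{eq:Xdecay} gives $X(r_{l+1})\le X(r_l)/2$. Hence
\[
|J_{r_j}|\le|J_{r_i}|+C\sum_{l=i}^{j-1}X(r_l)\le Cb(r_j).
\]
By \eqref{eq:X}, this proves \eqref{eq:morrey} for $r=r_j$, and hence for all $r\le1$.
\end{proof}

Next, we attach thin wires to the drop and gain a negative power of $\kappa$.

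\begin{lemma}[Smallness of the potential]\label{lem:holder}
We assume \ref{A1} and \ref{A2}. Then $u$ is continuous, and
\begin{equation}\label{eq:holder}
|u(x)-u(y)|\le C\kappa^{-1/4}(1+\lambda r)^{1/2}r^{1/2}\qquad\text{whenever }|x-y|\le r\le\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
1. Let $N$ and $T$ be given by Lemma~\ref{lem:tree} with $a=\kappa^{-1/2}$. For $z\in\R^3$, set $N_z:=z+rN$ and $T_z:=T((\cdot-z)/r)$. Then $\|T_z\|_{L^2}\le C\kappa^{1/2}r^{3/2}$ and $\|T_z\|_{L^1}\le Cr^3$. We put $g:=\one_{\R^3\setminus\Omega}\nabla u$. By \eqref{eq:primal} with $A=\Omega\cup N_z$, there is $w\in\calV$ with
\[
\int_{\R^3}|\nabla w|^2\dd x+\chi\int_{N_z}|g+\nabla w|^2\dd x\le2P(N_z)+\lambda|N_z|\le C\kappa^{-1/2}(1+\lambda r)r^2 .
\]
We apply the rescaled identity \eqref{eq:tree} to $u$ and to $w$ and find
\[
\int_{z+Q_r}\partial_1u\dd x=\int_{N_z}T_z\cdot(g+\nabla w)\dd x-\int_{z+Q_r}\partial_1w\dd x+\int_\Omega T_z\cdot\nabla u\dd x .
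\]
Consequently,
\[
\Big|\int_{z+Q_r}\partial_1u\dd x\Big|\le C\kappa^{-1/4}(1+\lambda r)^{1/2}r^{5/2}+\int_\Omega|T_z||\nabla u|\dd x .
\]
By Fubini's theorem and \eqref{eq:morrey}, the average of the last integral over $z\in y+Q_r$ is at most
\[
C\int_{\Omega\cap B_{2r}(y)}|\nabla u|\dd x\le C\kappa^{-1/2}(1+\lambda r)^{1/2}r^{5/2}.
\]
Rotating the tree gives the same bounds for $\partial_2u$ and $\partial_3u$. With $q_r:=r^{-3}\one_{Q_r}$ and $u_r:=u*q_r*q_r$, we have shown that
\[
\|\nabla u_r\|_{L^\infty}\le C\kappa^{-1/4}(1+\lambda r)^{1/2}r^{-1/2}.
\]

2. The kernel $q_r$ is the average of eight translates of $q_{r/2}$ by vectors of length less than $r/2$. Hence $\|u_r-u_{r/2}\|_{L^\infty}\le r\|\nabla u_{r/2}\|_{L^\infty}$. Summing over dyadic scales bounds $\|u-u_r\|_{L^\infty}$ by the right-hand side of \eqref{eq:holder}. Together with the bound for $\nabla u_r$, this proves the lemma.
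\end{proof}

The last estimate of this section is of a standard type, cf.\ \cite{DHV,FJ}. Its constant may depend on $\kappa$.

\begin{lemma}\label{lem:density}
We assume \ref{A1} and \ref{A2}. Then $|\Omega\cap B_r(x)|\ge c_\kappa r^3$ for all $x\in\overline\Omega$ and $r\le1/\lambda$. In particular, $\overline\Omega$ is compact.
\end{lemma}

\begin{proof}
It suffices to consider a point $x$ of density one. For $r\le1/\lambda\le1/2$, set
\[
d(r):=r^{-3}|\Omega\cap B_r|,\qquad \eta(r):=r^{-2}\int_{B_r}|\nabla u|^2\dd x,\qquad Z:=d^{2/3}+\eta .
\]
By \eqref{eq:morrey}, $Z\le C_2$ with a universal $C_2$. By Theorem~\ref{thm:tools}(b), we have, with $\alpha:=1-2/p>0$,
\[
I:=\int_{\Omega\cap B_{r/2}}|\nabla u|^2\dd x\le C_\kappa r^2d(r)^\alpha\eta(r).
\]
Let $\theta<1/4$. The harmonic replacement $h$ of $u$ in $B_{r/2}$ satisfies $\int_{B_{r/2}}|\nabla(u-h)|^2\dd x\le\chi^2I$. Thus $\eta(\theta r)\le C\theta\eta(r)+C_\kappa(\theta r)^{-2}I$.

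Next, we use \eqref{eq:remove} with $A=\Omega\setminus B_\rho$ for a suitable $\rho\in(r/4,r/2)$. Since $\lambda\delta\le0$ and $1+\delta/3\ge2/3$, the isoperimetric inequality gives
\[
c|\Omega\cap B_\rho|^{2/3}\le P(\Omega\cap B_\rho)\le2\calH^2(\Omega\cap\partial B_\rho)+2\kappa^2I\le8r^2d(r)+2\kappa^2I .
\]
Altogether,
\[
Z(\theta r)\le\Big(C\theta+C_\kappa\theta^{-2}\big(d(r)^{1/3}+d(r)^\alpha\big)\Big)Z(r).
\]
Hence there are $\theta$ and $\eps=\eps(\kappa)>0$ such that $d(r)\le\eps$ implies $Z(\theta r)\le Z(r)/2$.

Fix $n$ with $2^{-n}C_2\le\eps^{2/3}$ and suppose that $d(r)\le\theta^{3n}\eps$. Then $d(\theta^jr)\le\eps$ for $j\le n$, so $Z(\theta^nr)\le\eps^{2/3}$. The decay then continues for all larger $j$, and $d(\theta^jr)\to0$. This contradicts the choice of $x$. Compactness follows from the density bound and $|\Omega|=1$.
\end{proof}

\section{Main result: singular points of minimizing drops}\label{sec:main}

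\subsection{Abstract convergence result at high contrast}

Let $\kappa_k\to\infty$, and let $\tau_k,\eps_k,\ell_k\ge0$ satisfy $\tau_k\to0$, $\eps_k\to0$ and $\ell_k\to\ell<\infty$. For $\Omega_k\in\calY$, let $\omega_k:=1$ in $\Omega_k$ and $\omega_k:=1/\kappa_k$ elsewhere. We consider continuous functions $v_k\in H^1_\loc(\R^3)$ under one condition for each variable.
\begin{enumerate}[label=(\Roman*)]
\item\label{I} We have $\DIV(\omega_k\nabla v_k)=0$ in $\R^3$ and $v_k\ge0$ in $\Omega_k$, and $v_k/\kappa_k\to0$ locally uniformly.
\item\label{II} For every $A\in\calY$ with bounded $A\triangle\Omega_k$, and with $\delta:=|A|-|\Omega_k|$,
\[
-\tau_k^2\int_{\Omega_k\setminus A}|\nabla v_k|^2\dd x\le(1+\eps_k\delta)\big(P(A)-P(\Omega_k)\big)+\ell_k\delta .
\]
\end{enumerate}
No bound on the energy of $v_k$ is assumed. The limit therefore only sees the part of $\Omega_k$ on which $v_k$ stays bounded.

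\begin{proposition}\label{prop:abstract}
Assume \ref{I} and \ref{II}. Then a subsequence of $f_k:=\one_{\Omega_k}/(1+v_k^+)$ converges in $L^1_\loc$ and almost everywhere to a function $f$. If $G:=\{f>0\}$ has positive measure, then $\ell=0$, the set $G$ is a half-space or $\R^3$, and
\begin{equation}\label{eq:mean}
\fint_{B_\rho(y)}f\dd x\ge\tfrac12f(y)\qquad\text{for almost every }y\in G\text{ and all }\rho>0 .
\end{equation}
\end{proposition}

\begin{proof}
1. \emph{Bounds from the equation.} Let $\zeta\in C_c^\infty(\R^3)$. On $\{v_k<0\}$ we have $\omega_k=1/\kappa_k$. Testing with $\zeta^2v_k^-$ thus gives $\|\zeta\nabla v_k^-\|_{L^2}\le2\|v_k^-\nabla\zeta\|_{L^2}$. By \ref{I},
\begin{equation}\label{eq:leak}
\omega_k\nabla v_k^-\to0\quad\text{in }L^2_\loc .
\end{equation}
Put $h_k:=1/(1+v_k^+)$ and $L_k:=-\log h_k$. As in Moser's logarithmic estimate \cite{Moser}, we test with $\zeta^2h_k$ and get
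\[
\int\omega_k\zeta^2|\nabla L_k|^2\dd x=2\int\omega_k\zeta\,(\nabla L_k-\nabla v_k^-)\cdot\nabla\zeta\dd x .
\]
Since $\omega_k\le1$, it follows that
\begin{equation}\label{eq:log}
\int_{B_R}\omega_k|\nabla L_k|^2\dd x\le C_R\qquad\text{for every }R>0 .
\end{equation}
Condition \ref{II} with $A=\Omega_k\cup B_\rho(y)$ gives, for almost every $\rho$,
\begin{equation}\label{eq:perk}
P(\Omega_k;B_\rho(y))\le\calH^2(\partial B_\rho(y)\setminus\Omega_k)+\ell_k|B_\rho(y)\setminus\Omega_k| .
\end{equation}
Moreover, $|\nabla h_k|=h_k|\nabla L_k|$, and the distributional gradient of $f_k=\one_{\Omega_k}h_k$ satisfies, as a measure,
\begin{equation}\label{eq:leibniz}
\big|\nabla f_k-\one_{\Omega_k}\nabla h_k\big|\le P(\Omega_k;\cdot\,).
\end{equation}
Hence $(f_k)$ is bounded in $BV_\loc$, and a subsequence converges as claimed. From now on, let $|G|>0$.

2. \emph{A cheap cut.} Fix $R$. By Theorem~\ref{thm:tools}(c), for almost every $t>0$ the set $G_k^t:=\Omega_k\cap\{L_k<t\}=\{f_k>e^{-t}\}$ satisfies
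\begin{equation}\label{eq:cut}
P(G_k^t;B_R)+P(\Omega_k\setminus G_k^t;B_R)=P(\Omega_k;B_R)+2s_k(t),
\end{equation}
where $s_k(t):=P(\{L_k<t\};\Omega_k\cap B_R)$. The coarea formula and \eqref{eq:log} give
\[
\int_0^\infty s_k(t)\dd t=\int_{\Omega_k\cap B_R}|\nabla L_k|\dd x\le C_R .
\]
Let $n_k\to\infty$ so slowly that $e^{2n_k}\big(\tau_k+\|f_k-f\|_{L^1(B_R)}\big)\to0$. We choose $t_k\in(n_k,2n_k)$ such that \eqref{eq:cut} holds and $s_k(t_k)\le C_R/n_k$, and we put $G_k:=G_k^{t_k}$.

Then $|(G_k\setminus G)\cap B_R|\le e^{t_k}\|f_k-f\|_{L^1(B_R)}\to0$. Also $|(G\setminus G_k)\cap B_R|\to0$, because $f_k\to f$ almost everywhere. Thus $G_k\to G$ in $L^1(B_R)$, and by \eqref{eq:perk} and \eqref{eq:cut} the perimeters $P(G_k;B_R)$ are bounded. Finally, $|\nabla v_k|\le e^{t_k}|\nabla L_k|$ almost everywhere in $G_k$, so that
\begin{equation}\label{eq:cheap}
\tau_k^2\int_{G_k\cap B_R}|\nabla v_k|^2\dd x\le C_R(\tau_ke^{2n_k})^2\to0 .
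\end{equation}

3. \emph{The inequality for the shape.} Let $F$ have locally finite perimeter with $F\triangle G\Subset B_R$. We choose $\rho<R$ such that $F\triangle G\Subset B_\rho$, none of the sets involved has perimeter on $\partial B_\rho$, and $\calH^2((G_k\triangle G)\cap\partial B_\rho)\to0$ along a subsequence. We use \ref{II} with
\[
A_k:=(F\cap B_\rho)\cup(G_k\setminus B_\rho)\cup(\Omega_k\setminus G_k).
\]
Here $A_k\triangle\Omega_k\subset B_\rho$ and $\Omega_k\setminus A_k\subset G_k\cap B_\rho$. Subadditivity and \eqref{eq:cut} give
\[
P(A_k)-P(\Omega_k)\le P(F;B_\rho)-P(G_k;B_\rho)+o(1),\qquad
|A_k|-|\Omega_k|\le|F\cap B_\rho|-|G_k\cap B_\rho| .
\]
The factor $1+\eps_k\delta$ tends to $1$. By \eqref{eq:cheap} and lower semicontinuity of the perimeter,
\[
P(G;B_R)+\ell|G\cap B_R|\le P(F;B_R)+\ell|F\cap B_R| .
\]
This holds for every $R$. With $F=G\setminus B_s$, we see that $V(s):=|G\cap B_s|$ satisfies $\ell V\le V'$ almost everywhere. Since $V$ is eventually positive and grows at most cubically, $\ell=0$. Thus $G$ minimizes the perimeter locally in $\R^3$. By Theorem~\ref{thm:tools}(e), it is a half-space or $\R^3$.

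4. \emph{The inequality for the potential.} By \eqref{eq:log}, we may assume that $\one_{\Omega_k}\nabla h_k=-f_k\nabla L_k$ converges weakly in $L^2_\loc$ to some $\xi$. Outside $G$ we have $f_k\to0$, and hence $\xi=0$ there. For a ball $B\Subset G$ we have $|B\setminus\Omega_k|\to0$. By \eqref{eq:perk}, the perimeter of $\Omega_k$ in any smaller concentric ball tends to zero. Hence \eqref{eq:leibniz} shows that $\xi=\nabla f$ in $G$.

For $0\le\zeta\in C_c^\infty(\R^3)$, we test the equation with $\zeta h_k^2$. Since $h_k^2\nabla v_k=-\nabla h_k-\nabla v_k^-$, we obtain
\[
\int\omega_k(\nabla h_k+\nabla v_k^-)\cdot\nabla\zeta\dd x=-2\int\omega_k\zeta h_k^3|\nabla v_k^+|^2\dd x\le0 .
\]
Outside $\Omega_k$ we have $\omega_k|\nabla h_k|\le\kappa_k^{-1/2}\omega_k^{1/2}|\nabla L_k|$. By \eqref{eq:leak} and \eqref{eq:log}, the limit is
\[
\int_G\nabla f\cdot\nabla\zeta\dd x\le0 .
\]
If $G=\R^3$, then $f$ is subharmonic and \eqref{eq:mean} follows. Otherwise, the even reflection of $f|_G$ across $\partial G$ is subharmonic in $\R^3$. For $y\in G$, the reflection maps $B_\rho(y)\setminus\overline G$ into $B_\rho(y)\cap G$. The mean value inequality therefore gives \eqref{eq:mean}.
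\end{proof}

\subsection{Formation of singularities}

We can now state the main theorem.

\begin{theorem}\label{thm:main}
There are universal constants $\kappa_*\ge2$ and $0<c_*<C_*$ with the following property. For $\kappa\ge\kappa_*$ and $E>0$, minimizing drops exist, and each minimizing drop $\Omega$ with potential $u$ satisfies:
\begin{enumerate}[label=(\roman*)]
\item If $E\le c_*\kappa^{-5/12}$, then $|\Omega\triangle B|\le C\kappa^{-1/24}$ for some ball $B$ of unit volume.
\item If $E\ge C_*\kappa^{-5/12}$, then $P(\Omega)\ge c\kappa^{1/6}$, the set $\overline\Omega$ is compact, and $u$ is not constant on it. Every point $x_0$ at which $u|_{\overline\Omega}$ attains its minimum or its maximum is a singular point of $\Omega$, and
\begin{equation}\label{eq:growth}
0<\liminf_{r\to0}\,r\fint_{B_r(x_0)}|\nabla u|^2\dd x\le\limsup_{r\to0}\,r\fint_{B_r(x_0)}|\nabla u|^2\dd x<\infty .
\end{equation}
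In particular, $\Omega$ has at least two singular points.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:entire}
For every $\kappa\ge\kappa_*$ there is an entire minimizer $(\Omega_*,u_*)$ in $\R^3$ such that $0$ is a singular point of $\Omega_*$.
\end{corollary}

Both statements are proved in the next subsection, by combining Section~\ref{sec:prelim} with Lemmas~\ref{lem:scales} and~\ref{lem:blowup}.

\subsection{Proof of the main result}

We assume \ref{A1} and \ref{A2}. Let $x_0$ be a minimum point or a maximum point of $u|_{\overline\Omega}$. We set $v:=\pm\kappa(u-u(x_0))$, with the sign chosen such that $v\ge0$ in $\overline\Omega$. With $\tau:=\kappa^{-1/8}$, we define
\[
\Theta(r):=\frac{|\Omega\cap B_r(x_0)\cap\{v<\tau\sqrt r\}|}{|B_r|}.
\]
At a smooth boundary point, $\Theta(r)$ would tend to $1/2$ as $r\to0$.

\begin{lemma}\label{lem:scales}
There is a universal $\kappa_*$ such that $\kappa\ge\kappa_*$ implies $\Theta(r)<1/8$ for all $r\in(0,1/\lambda]$.
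\end{lemma}

\begin{proof}
1. We claim that, for $\kappa$ above a universal bound,
\begin{equation}\label{eq:step}
\lambda r\le1\ \text{ and }\ \Theta(r)\ge\tfrac18\qquad\Longrightarrow\qquad100\lambda r\le1\ \text{ and }\ \Theta(100r)\ge\tfrac18 .
\end{equation}
If the premise held for one $r>0$, iteration would give $100^n\lambda r\le1$ for all $n$. This is impossible because $\lambda>0$. So \eqref{eq:step} implies the lemma.

2. Suppose that \eqref{eq:step} fails for a sequence of minimizing drops satisfying \ref{A2}, with $\kappa_k\to\infty$, multipliers $\lambda_k$ and radii $r_k$. By \eqref{eq:lambda}, $r_k\le1/\lambda_k\to0$. We rescale the $k$-th drop and its function $v$ by
\[
\Omega_k:=\frac{\Omega-x_0}{r_k},\qquad v_k(x):=\frac{v(x_0+r_kx)}{\tau_k\sqrt{r_k}},\qquad\tau_k:=\kappa_k^{-1/8}.
\]
For fixed $R$ and large $k$, Lemma~\ref{lem:holder} gives $|v_k|/\kappa_k\le C_R\kappa_k^{-1/8}$ in $B_R$. Hence \ref{I} holds. Dividing \eqref{eq:remove} by $r_k^2$ gives \ref{II} with $\eps_k=r_k^3/3$ and $\ell_k=\lambda_kr_k\le1$. After passing to a subsequence, Proposition~\ref{prop:abstract} applies.

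3. The premise in \eqref{eq:step} says that $|\{f_k>1/2\}\cap B_1|\ge|B_1|/8$. Thus $\{f\ge1/2\}\cap B_1$ has positive measure. It follows that $\lambda_kr_k\to0$. Moreover, \eqref{eq:mean} at a point of this set with $\rho=99$ gives $\int_{B_{100}}f\dd x\ge|B_{99}|/4$. Since $\Theta(100r_k)$ is the volume fraction of $\{f_k>1/11\}$ in $B_{100}$, and $f_k\le1$, we conclude that
\[
\liminf_{k\to\infty}\Theta(100r_k)\ge\fint_{B_{100}}f\dd x-\frac1{11}\ge\frac{0.99^3}4-\frac1{11}>\frac18 .
\]
So both conclusions in \eqref{eq:step} hold for large $k$, a contradiction.
\end{proof}

From now on, $\kappa\ge\kappa_*$, $E$ and $\Omega$ are fixed. For $r_j\to0$, we consider the blow-up sequence
\[
\Omega_j:=\frac{\Omega-x_0}{r_j},\qquad u_j(x):=\frac{u(x_0+r_jx)-u(x_0)}{\sqrt{r_j}} .
\]

\begin{lemma}\label{lem:blowup}
Along a subsequence, $\Omega_j\to\Omega_*$ in $L^1_\loc$, and $u_j\to u_*$ locally uniformly and in $H^1_\loc$. Every such limit is an entire minimizer with $u_*\not\equiv0$. The set $\Omega_*$ is not $\emptyset$, $\R^3$, or a half-space.
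\end{lemma}

\begin{proof}
1. By \eqref{eq:per}, \eqref{eq:morrey} and \eqref{eq:holder}, a subsequence converges as stated, at first only weakly in $H^1_\loc$. We may assume that $\sigma_{\Omega_j}\to\sigma_{\Omega_*}$ almost everywhere. Testing the equation for $u_j$ with $\zeta^2(u_j-u_*)$ then gives strong convergence. The limit satisfies $\DIV(\sigma_{\Omega_*}\nabla u_*)=0$ and, by \eqref{eq:holder} and Lemma~\ref{lem:density},
\begin{equation}\label{eq:limit}
u_*(0)=0,\qquad|u_*(x)-u_*(y)|\le C|x-y|^{1/2},\qquad|\Omega_*\cap B_R|\ge c_\kappa R^3
\end{equation}
for all $x,y\in\R^3$ and $R>0$.

Let $A$, $Y$ and $B$ be as in Definition~\ref{def:local}. We choose a ball $B_\rho\supset B$ as in Step~3 of the proof of Proposition~\ref{prop:abstract}. We then apply the rescaled inequality \eqref{eq:dual} to $Y$ and $(A\cap B_\rho)\cup(\Omega_j\setminus B_\rho)$. The volume term has the coefficient $\lambda r_j\to0$, and the factor in front of the perimeters tends to $1$. The field terms converge, and the perimeter is lower semicontinuous. Thus $(\Omega_*,u_*)$ is an entire minimizer.

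2. Suppose that $u_*\equiv0$. The choice $Y=0$ shows that $\Omega_*$ minimizes the perimeter locally. By Theorem~\ref{thm:tools}(e) and \eqref{eq:limit}, it is $\R^3$ or a half-space whose closure contains $0$. Since $\kappa|u_j|<\tau$ in $B_1$ for large $j$, we get
\[
\Theta(r_j)\to|\Omega_*\cap B_1|/|B_1|\ge1/2 .
\]
This contradicts Lemma~\ref{lem:scales}.

3. By \eqref{eq:limit}, $\Omega_*\ne\emptyset$. Suppose that $\Omega_*$ is $\R^3$ or a half-space. Then $\sigma_{\Omega_*}$ depends only on $x\cdot\nu$ for some unit vector $\nu$. For $z\perp\nu$, the function $u_*(\cdot+z)-u_*$ is a bounded entire solution. It is constant by Theorem~\ref{thm:tools}(f), and the constant is zero because $u_*$ grows sublinearly. So $u_*$ depends only on $x\cdot\nu$, and $\sigma_{\Omega_*}\partial_\nu u_*$ is constant. Sublinear growth forces $u_*\equiv0$, which contradicts Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
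Existence is Lemma~\ref{lem:exist}. Part (i) and the perimeter bound are Proposition~\ref{prop:critical}, and compactness is Lemma~\ref{lem:density}. In case (ii) we have $W(\Omega)\ge-m>0$, so \eqref{eq:W} shows that $u$ is not constant on $\Omega$. By Lemma~\ref{lem:blowup}, $x_0$ is a singular point.

The upper bound in \eqref{eq:growth} follows from \eqref{eq:morrey}. If the lower bound failed, there would be $s_j\to0$ with $\eta_j:=s_j^{-2}\int_{B_{s_j}(x_0)}|\nabla u|^2\dd x\to0$. Choose $R_j\to\infty$ with $R_j^2\eta_j\to0$, and put $r_j:=s_j/R_j$. Then
\[
\int_{B_{R_j}}|\nabla u_j|^2\dd x=R_j^2\eta_j\to0 .
\]
Hence $u_*\equiv0$, contrary to Lemma~\ref{lem:blowup}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entire}]
Take a limit $(\Omega_*,u_*)$ from Lemma~\ref{lem:blowup}. By a diagonal argument, each blow-up limit of $\Omega_*$ at $0$ is also a blow-up limit of $\Omega$ at $x_0$. So $0$ is a singular point of $\Omega_*$.
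\end{proof}

\section{Concluding remarks}\label{sec:concl}

Theorem~\ref{thm:main} concerns global minimizers and does not exclude smooth metastable equilibria. The constant $\kappa_*$ comes from a compactness argument, and we do not relate it to the value $17.6$ of \cite{LHL,RC}. For $E\le c_*\kappa^{-5/12}$, we have proved closeness to a ball in measure, but not smoothness.

Both the dimension and the min--max structure enter through Lemma~\ref{lem:holder}. In the plane, a thin wire does not have small perimeter. In the joint minimization problem of \cite{AB,Lin}, adding a highly conducting wire raises the field energy. Our argument says nothing about these two cases.

The geometry of the singularities remains open. We do not know whether the blow-up limits are unique or are cones. Since branched wires are such efficient competitors, we expect that minimizers branch near their tips and have infinitely many singular points. We have no proof of this.

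\appendix

\section{Auxiliary tools}

We use the following known results.

\begin{theorem}\label{thm:tools}
\begin{enumerate}[label=(\alph*)]
\item {\rm(\cite{FL})} A sequence of sets in $\R^3$ with unit volume and bounded perimeter has a subsequence that converges in $L^1_\loc$, after translations, to a set of positive measure.
\item {\rm(\cite{Meyers})} For each $\kappa$ there is $p>2$ such that, for measurable $A$, every $H^1$ solution of $\DIV(\sigma_A\nabla w)=\DIV F$ in $B_r$ satisfies
\[
\Big(\fint_{B_{r/2}}|\nabla w|^p\dd x\Big)^{1/p}\le C_\kappa\Big(\fint_{B_r}|\nabla w|^2\dd x\Big)^{1/2}+C_\kappa\Big(\fint_{B_r}|F|^p\dd x\Big)^{1/p}.
\]
In particular, letting $r\to\infty$ gives $\|\nabla\varphi_A\|_{L^p}\le C_\kappa E|A|^{1/p}$ for $A\in\calY$.
\item {\rm(\cite[Theorem 16.3]{Maggi})} Let $A$ and $F$ have locally finite perimeter, let $A$ coincide with its set of points of density one, and let $U$ be open and bounded. Then
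\[
P(A\cap F;U)+P(A\setminus F;U)=P(A;U)+2P(F;A\cap U).
\]
\item {\rm(\cite{FMP})} If $A\in\calY$ and $|A|=1$, then $|A\triangle B|^2\le C(P(A)-P(B))$ for some ball $B$ of unit volume.
\item {\rm(\cite[Chapter 17]{Giusti})} A subset of $\R^3$ that minimizes the perimeter under all compact perturbations is $\emptyset$, $\R^3$, or a half-space.
\item {\rm(\cite{Moser})} Bounded solutions of $\DIV(\sigma_A\nabla w)=0$ in $\R^3$ are constant.
\end{enumerate}
\end{theorem}

The next lemma thickens the dyadic transport path of \cite{Xia}. It carries a unit flux between two opposite faces of a cube.

\begin{lemma}[A tree of wires]\label{lem:tree}
For $a\in(0,1]$ there are a set $N\subset\overline{Q_1}$ and a field $T\in L^2(\R^3,\R^3)$ vanishing outside $N$ such that
\[
P(N)\le Ca,\qquad|N|\le Ca^2,\qquad\|T\|_{L^2}\le C/a,
\]
and
\begin{equation}\label{eq:tree}
\int_NT\cdot\nabla\psi\dd x=\int_{Q_1}\partial_1\psi\dd x\qquad\text{for all }\psi\in H^1_\loc(\R^3).
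\end{equation}
\end{lemma}

\begin{proof}
For $j\ge0$, divide the section $\{x_1=\frac12-2^{-j-1}\}$ of $Q_1$ into $4^j$ congruent squares. In each square, place the concentric disc of radius $a_j:=\frac a2(2/5)^j\le2^{-j-1}$. Join this disc to each of the four discs of generation $j+1$ that lie over its square by taking the convex hull of the two discs. We call these hulls, and their mirror images in $\{x_1=0\}$, the wires of generation $j$. Let $N$ be the union of all wires. Almost every point lies in at most four of them.

The section of a wire at height $x_1$ is a disc with center $z(x_1)$ and radius $b(x_1)$. The functions $z$ and $b$ are affine with slopes bounded by $C$. On a wire of generation $j$, consider the field
\[
\frac{4^{-j-1}}{\pi b^2}\Big(1,\ \dot z+\frac{\dot b}{b}(x'-z)\Big),
\]
and let $T$ be the sum of all these fields. For smooth $\psi$, differentiate the mean of $\psi$ over the section with respect to $x_1$. This shows that the wire contributes to $\int T\cdot\nabla\psi\dd x$ exactly $4^{-j-1}$ times the mean of $\psi$ over its right end minus the mean over its left end.

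The wires of generation $j$ have total perimeter at most $C2^ja_j\le Ca(4/5)^j$ and total volume at most $C2^ja_j^2\le Ca^2(8/25)^j$. Their contribution to $\int|T|^2\dd x$ is at most $C8^{-j}a_j^{-2}\le Ca^{-2}(25/32)^j$. Summation gives the three bounds. The contributions to $\int T\cdot\nabla\psi\dd x$ telescope to the difference of the integrals of $\psi$ over the faces $\{x_1=\pm\frac12\}$ of $Q_1$. This is \eqref{eq:tree} for smooth $\psi$, and the general case follows by density.
\end{proof}

By Step~2 of the proof of Proposition~\ref{prop:critical}, the tree with $a=\kappa^{-1/2}$ shows that the following bound is optimal up to a constant.

\begin{lemma}[Polarization energy and perimeter]\label{lem:polar}
For all $A\in\calY$, we have $W(A)\le CE^2\kappa^{3/4}P(A)^{3/2}$.
\end{lemma}

\begin{proof}
1. We may assume $|A|>0$. Each point of $A$ is the center of a ball of which $A$ fills exactly one half. By the relative isoperimetric inequality and Vitali's covering lemma, $A$ is covered by balls $B_{r_i}(y_i)$ with $\sum_ir_i^2\le CP(A)$. This is the classical boxing argument.

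Fix $b>0$, and let $U$ be the union of the finitely many balls with $r_i>b$. Then $|A\setminus U|\le CbP(A)$. The measure $\mu:=\sum_{r_i>b}r_i\delta_{y_i}$ has total mass $S\le CP(A)/b$. The set
\[
O:=\{x:\mu(B_{2\rho}(x))\ge\rho/4\text{ for some }\rho>0\}
\]
is bounded, and Vitali's lemma gives $|O|\le CS^3$.

2. Let $d_U(x,y)$ be the infimum, over polygonal paths from $x$ to $y$, of the length traveled outside $U$. Let $x\notin O$ and $\rho:=|x-y|>0$. Every ball of $U$ satisfies $r_i\le|x-y_i|/8$. Hence those meeting $B_\rho(x)$ have their centers in $B_{2\rho}(x)$, and their diameters add up to less than $\rho/2$. Since $|\cdot-x|$ takes all values in $(0,\rho)$ along a path from $x$ to $y$, we get $d_U(x,y)\ge|x-y|/2$.

3. By Step~2, the function
\[
w(y):=\inf_{x\notin O}\{x\cdot e_1+2d_U(x,y)\}
\]
is finite and equals $y\cdot e_1$ outside $O$. It is $2$-Lipschitz and locally constant in $U$. The test potential $\psi(y):=E(w(y)-y\cdot e_1)$ therefore gives
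\[
W(A)\le9E^2|O|+4\chi E^2|A\setminus U|\le CE^2\big(P(A)^3b^{-3}+\kappa bP(A)\big).
\]
The choice $b=\kappa^{-1/4}P(A)^{1/2}$ finishes the proof.
\end{proof}

\end{document}
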